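\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{chunk}[theorem]{}

\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}

\title[On ideals containing a regular sequence of quadrics]{On Serre lifts and ideals containing a regular sequence of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

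\begin{document}

\begin{abstract}
We prove the Eisenbud--Green--Harris conjecture and the lex-plus-powers conjecture for regular sequences of quadrics over every field; the new case is that of positive characteristic. In characteristic $p$ we also prove both conjectures for forms of a common degree $p^e$. The proof uses an analogue, for noncommutative regular algebras, of the length bound for Serre liftable modules. In addition, we show that every standard graded artinian complete intersection has the Sperner property.
\end{abstract}

\maketitle

\section*{Introduction.}

Let $S=k[x_1,\dots,x_n]$ be a polynomial ring over a field, and let $I$ be a homogeneous ideal containing a regular sequence of forms of degrees $2\le a_1\le\dots\le a_c$. Eisenbud, Green, and Harris conjectured that some homogeneous ideal containing $x_1^{a_1},\dots,x_c^{a_c}$ has the Hilbert function of $I$ \cite{EGH93,EGH96}. Their original conjecture is the case of quadrics. By Clements and Lindstr\"om \cite{CL}, such an ideal can be taken to be \textit{lex-plus-powers}, that is, the sum of $(x_1^{a_1},\dots,x_c^{a_c})$ and a lexsegment ideal. Evans' lex-plus-powers conjecture adds that the graded Betti numbers of this ideal are at least those of $I$; see \cite{FR}.

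Both conjectures were recently proved in characteristic zero, for all degrees, by OpenAI \cite{OAI1,OAI2}. This does not settle positive characteristic, where an ideal need not lift to characteristic zero with the same Hilbert function \cite{Vakil}. Over an arbitrary field, the conjecture on Hilbert functions is known when the degrees grow quickly \cite{CM} and when the forms are products of linear forms \cite{Abe15}. For quadrics there are results for generic forms \cite{Gasharov,HP}, for at most four variables \cite{Chen}, and for almost complete intersections in six variables \cite{Abe26}. The conjecture on Betti numbers is known when the regular sequence consists of monomials \cite{MM}. We settle both conjectures for quadrics, and for one infinite family of degrees in each positive characteristic.

\begin{introthm}\label{thmA}
Let $k$ be a field and $\delta\ge2$ an integer which is either $2$ or a power of the characteristic of $k$. If a homogeneous ideal $I\subseteq S$ contains a regular sequence of $c$ forms of degree $\delta$, then there is a lex-plus-powers ideal $J\supseteq(x_1^\delta,\dots,x_c^\delta)$ with the Hilbert function of $I$, and
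\[\beta_{i,j}(I)\le\beta_{i,j}(J)\qquad\text{for all } i,j.\]
\end{introthm}

One step of our proof resembles an argument of KC and Soto Levins \cite{KS}. They bound the length of a module from below by lifting it to a regular ring and computing an intersection multiplicity there. The lift is allowed to have higher Tor's, provided it has the largest possible dimension; they call this a \textit{Serre lift}. We use a similar bound for a noncommutative regular algebra built from the regular sequence. Every nonzero graded left ideal of this algebra is a Serre lift, and the resulting length bound says that the algebra has no zero divisors; see Corollary \ref{division}.

The algebra therefore has a division algebra of fractions. With coefficients in it, we find commuting linear forms whose $\delta$th powers generate the given complete intersection. Theorem \ref{thmA} follows by taking initial terms in these new coordinates. The strategy of using commuting forms over a division algebra is due to \cite{OAI1}, although we use no result of \cite{OAI1,OAI2}. For quadrics our algebra is a tensor power of a graded Clifford algebra, whose ring-theoretic properties are known \cite{AL,LeBruyn}. For $\delta=p^e$ we construct it from a restricted Lie algebra.

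Theorem \ref{thmA} gives a sharp Cayley--Bacharach bound; see Corollary \ref{CB}. The same change of coordinates, with matrix coefficients, proves the Sperner property for complete intersections of arbitrary degrees over any field; see Theorem \ref{sperner}. Harima, Wachi, and Watanabe \cite{HWW} had deduced this property from the Eisenbud--Green--Harris conjecture.

The last section contains examples explaining the choice of coefficients. We do not prove the two conjectures for other degree sequences in positive characteristic, and Example \ref{limits} shows where our construction stops.

\section{Serre lifts over regular algebras.}

\noindent In this section $Q$ is a graded $k$-algebra with $Q_0=k$, not necessarily commutative. It comes with a central subring $Z$, a polynomial ring on finitely many homogeneous elements of positive degree, over which $Q$ is finite and free. We call these elements the \textit{variables} of $Z$. Modules are finitely generated graded left modules, and their dimension is measured over $Z$.

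\begin{chunk}\label{setup}
Set $R=Q/Z_+Q$ and $e(R)=\dim_kR=\rank_ZQ$. We say that $Q$ is \textit{regular} if $\Tor_i^Q(k,k)=0$ for $i\gg0$. In that case $k$ has a finite free resolution as a right module, so the minimal free resolution of every $Q$-module $L$ is finite. We then put
\[\chi^Q(R,L)=\sum_{i\ge0}(-1)^i\dim_k\Tor_i^Q(R,L).\]
By the K\"unneth formula, a tensor product over $k$ of regular algebras is regular.
\end{chunk}

Since $R$ is artinian, the definition in \cite{KS} takes the following form.

\begin{definition}
A $Q$-module $L$ is a \textit{Serre lift} of the $R$-module $M=R\otimes_QL$ if $\dim L=\dim Q$. Equivalently, $\rank_ZL>0$.
\end{definition}

The next result is the analogue of the length bound in \cite[Theorem A]{KS}.

\begin{proposition}\label{length}
If $Q$ is regular and $L$ is a Serre lift of $M$, then
\[\ell(M)\ \ge\ \chi^Q(R,L)\ =\ \rank_ZL\ \ge\ e(R).\]
\end{proposition}

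\begin{proof}
Let $G$ be the minimal free resolution of $L$ and set $b=\sum_i(-1)^i\rank_QG_i$. Counting dimensions in $R\otimes_QG$ gives $\chi^Q(R,L)=b\,e(R)$, and counting ranks over $Z$ gives $\rank_ZL=b\,e(R)$. This rank is positive, so $b\ge1$. Finally, $\ell(M)$ is the minimal number of generators of $L$ over $Z$, which is at least $\rank_ZL$.
\end{proof}

The following consequence belongs to a classical family of results on noncommutative rings of finite global dimension; compare \cite{Walker}.

\begin{corollary}\label{division}
Let $K$ be the fraction field of $Z$. If $Q$ is regular, then $Q\otimes_ZK$ is a finite-dimensional division algebra over $K$.
\end{corollary}

\begin{proof}
Let $u\in Q$ be nonzero and homogeneous. The left ideal $Qu$ is nonzero and torsion-free over $Z$, so it is a Serre lift of $R\otimes_QQu$. Proposition \ref{length} gives $\rank_ZQu\ge\rank_ZQ$. Hence the kernel of $Q\to Qu$ has rank zero, and being torsion-free it vanishes. Products of nonzero homogeneous elements are therefore nonzero, so $Q$ is a domain. Thus $Q\otimes_ZK$ is a domain of finite dimension over $K$.
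\end{proof}

To recognize regular algebras we use two versions of Dade's lemma.

\begin{chunk}\label{dade}
Assume that $k$ is algebraically closed.
\begin{enumerate}
\item A finite-dimensional graded module over an exterior algebra $\bigwedge V$ is free if it is free over $k[v]/(v^2)$ for every nonzero $v\in V$ \cite[Section 3]{AAH}.
\item Let $\g$ be a finite-dimensional restricted Lie algebra in characteristic $p$, with restricted enveloping algebra $u(\g)$. A finite-dimensional $u(\g)$-module is projective if it is free over $k[y]/(y^p)$ for every nonzero $y\in\g$ with $y^{[p]}=0$; see \cite{FP} and \cite[Section 7]{SFB}.
\end{enumerate}
\end{chunk}

\begin{lemma}\label{criterion}
Let $m\ge2$, and let $Y$ be a set of elements of $Q$, not necessarily homogeneous, with the following properties.
\begin{enumerate}
\item For each $y\in Y$, the power $y^m$ is a nonzero $k$-linear combination of the variables of $Z$.
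\item An $R$-module is projective if, for each $y\in Y$, it is free over $k[X]/(X^m)$ with $X$ acting as $y$.
\end{enumerate}
Then $Q$ is regular.
\end{lemma}

\begin{proof}
Let $\Omega$ be the $(\dim Z)$th syzygy of $k$ over $Q$. It is free over $Z$ by Hilbert's syzygy theorem. Fix $y\in Y$, write $w=y^m$, and let $Z'=Z[X]/(X^m-w)$ act on $\Omega$ through $X\mapsto y$. By (1), $Z'$ is a polynomial ring, and it is finite over $Z$. Since $\Omega$ is free over $Z$, it is locally maximal Cohen--Macaulay over $Z'$, hence projective over $Z'$. So $\Omega/Z_+\Omega$ is free over $Z'/Z_+Z'=k[X]/(X^m)$.

By (2), the graded $R$-module $\Omega/Z_+\Omega$ is projective, hence free. Lifting a homogeneous basis gives a surjection from a free $Q$-module onto $\Omega$. Its source and target are free over $Z$ of the same rank, so it is an isomorphism. Thus $k$ has a finite free resolution.
\end{proof}

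\begin{proposition}\label{construction}
Let $k$ be algebraically closed, let $\delta$ be as in Theorem \ref{thmA}, and let $f_1,\dots,f_c$ be a regular sequence of forms of degree $\delta$ in $E=k[x_1,\dots,x_c]$. Then there are a regular algebra $Q$, distinct variables $z_1,\dots,z_c$ of its subring $Z$, and an element $T\in Q\otimes_kE_1$ such that
\[T^\delta=z_1f_1+\dots+z_cf_c\qquad\text{in }Q\otimes_kE.\]
\end{proposition}

\begin{proof}
Let $V$ have basis $\varepsilon_1,\dots,\varepsilon_c$, placed in degree one, and identify it with $k^c$. In both cases below, $T=\sum_i\varepsilon_ix_i$. The forms $f_j$ are linearly independent, and they have no common zero in $V\setminus\{0\}$.

\smallskip
\textit{The case $\delta=2$.} Let $Z=k[z_1,\dots,z_c]$ with $\deg z_j=2$, and let $Q$ be the Clifford algebra over $Z$ of the quadratic form $\sum_jz_jf_j$ on $Z\otimes_kV$. It is free of rank $2^c$ over $Z$, its defining relations say that $T^2=\sum_jz_jf_j$, and $R=\bigwedge V$. For nonzero $v\in V$ we have $v^2=\sum_jf_j(v)z_j\ne0$. Hence $Q$ is regular by Lemma \ref{criterion} and \ref{dade}(1), with $Y=V\setminus\{0\}$.

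\smallskip
\textit{The case $\delta=p^e$, where $p=\operatorname{char}k$.} We refer to \cite[Chapter V]{Jacobson} for restricted Lie algebras. Let $\F=\bigoplus_{i\ge1}\F_i$ be the restricted Lie subalgebra of the tensor algebra of $V$ generated by $V$. By Jacobson's formula, $\F\otimes_kE$ is closed under $p$th powers, so $T^\delta\in\F_\delta\otimes_kE_\delta$. Applying a linear functional $\varphi$ on $E_\delta$ gives a symmetric tensor
\[\varphi(T^\delta)=\sum_{i_1,\dots,i_\delta}\varphi(x_{i_1}\cdots x_{i_\delta})\,\varepsilon_{i_1}\otimes\dots\otimes\varepsilon_{i_\delta}\ \in\ \F_\delta .\]
The map $\varphi\mapsto\varphi(T^\delta)$ is injective, and it sends evaluation at $v$ to $v^{\otimes\delta}$. Set
\[W=\{\varphi(T^\delta):\varphi(f_1)=\dots=\varphi(f_c)=0\},\qquad\h=\F/(W+\F_{>\delta}),\qquad\g=\h/\h_\delta.\]
Then $\h$ and $\g$ are finite-dimensional graded restricted Lie algebras, and $\h_\delta$ is central in $\h$. The image of $T^\delta$ in $\h_\delta\otimes_kE_\delta$ is killed by every $\varphi$ vanishing on the $f_j$, so it has the form $\sum_jz_jf_j$ with $z_j\in\h_\delta$. The injectivity above shows that $z_1,\dots,z_c$ are linearly independent. Extend them to a basis $\mathcal Z$ of $\h_\delta$, and choose a homogeneous basis $\mathcal B$ of $\h_{<\delta}=\F_{<\delta}$.

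For $y\in\h$, the element $\xi(y)=y^p-y^{[p]}$ is central in the enveloping algebra $U(\h)$, and $\xi$ is additive and $p$-semilinear. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal Z$ and the $\xi(b)$ with $b\in\mathcal B$ generate a polynomial ring over which $U(\h)$ is finite and free. Define
\[Q=U(\h)\big/\big(\xi(b):b\in\mathcal B,\ p\deg b\le\delta\big).\]
It is finite and free over the polynomial ring $Z$ whose variables are the elements of $\mathcal Z$ and the $\xi(b)$ with $p\deg b>\delta$. Moreover $R=u(\g)$. For $pi\le\delta$, the $p$th power in $Q\otimes_kE$ of an element of $\h_i\otimes_kE$ equals its restricted $p$th power. Applying this $e$ times gives $T^\delta=\sum_jz_jf_j$ in $Q\otimes_kE$.

Let $Y$ be the set of nonzero $y\in\h_{<\delta}$ with $y^{[p]}\in\h_\delta$. Condition (2) of Lemma \ref{criterion} holds with $m=p$ by \ref{dade}(2). For $y\in Y$, the element $y^p=\xi(y)+y^{[p]}$ of $Q$ is a linear combination of the variables of $Z$. It remains to see that it is nonzero.

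Suppose it vanishes. The two summands involve different variables, so both vanish. From $\xi(y)=0$ in $Q$ we see that $y$ has no component of degree greater than $\delta/p$. Let $u\in\F_i$ be its lowest nonzero component. From $y^{[p]}=0$ we get $u^{[p]}=0$ in $\h$. Since $u^{\otimes p}\ne0$, this forces $pi=\delta$ and $u^{\otimes p}\in W$. In particular $u^{\otimes p}$ is symmetric.

Let $v,v'\in V$ be obtained by contracting the last $i-1$ positions of $u$ with two functionals. As $u^{\otimes p}$ is invariant under exchanging positions $1$ and $i+1$, we have $v\otimes v'=v'\otimes v$. All such contractions are therefore proportional to a single $v\ne0$, and $u^{\otimes p}\in v\otimes V^{\otimes(\delta-1)}$. By symmetry, $u^{\otimes p}$ is a nonzero multiple of $v^{\otimes\delta}$. Then $v^{\otimes\delta}\in W$, which says that $f_1(v)=\dots=f_c(v)=0$. This contradiction shows that Lemma \ref{criterion} applies, so $Q$ is regular.
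\end{proof}

\section{Main Results.}

We first record the effect of a change of coordinates with noncommutative coefficients.

\begin{lemma}\label{coordinates}
Let $D$ be a nonzero finite-dimensional algebra over a field $K$, and set $S=K[x_1,\dots,x_n]$ and $P=K[y_1,\dots,y_n]$. Suppose that $t_1,\dots,t_n\in D\otimes_KS_1$ commute and generate a left ideal of finite codimension in $D\otimes_KS$. Then
\[\theta\colon D\otimes_KP\longrightarrow D\otimes_KS,\qquad b\otimes g\longmapsto b\cdot g(t_1,\dots,t_n)\]
is bijective. If $I\subseteq S$ is a homogeneous ideal, then $N=\theta^{-1}(D\otimes_KI)$ is a graded $P$-submodule, stable under left multiplication by $D$. Its Hilbert function over $K$ and its graded Betti numbers over $P$ are $\dim_KD$ times those of $I$.
\end{lemma}

\begin{proof}
Let $y_i$ act on $U=D\otimes_KS$ as right multiplication by $t_i$. This makes $U$ a graded module over the commutative ring $K[x_1,\dots,x_n,y_1,\dots,y_n]$. It is finite and free over $S$, hence Cohen--Macaulay of dimension $n$. By hypothesis $y_1,\dots,y_n$ is a system of parameters on $U$, so $U$ is finite and free over $P$. The Hilbert series of $U$ is $(\dim_KD)/(1-s)^n$, so a $K$-basis of $U_0=D$ is a $P$-basis of $U$. Thus $\theta$ is bijective. It is left $D$-linear and $P$-linear, and $D\otimes_KI$ is a two-sided ideal. This gives all the claims except the one on Betti numbers.

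Let $G$ be the minimal $S$-free resolution of $I$. Since $S$ is central in $U$, the complex $D\otimes_KG$ is a $P$-free resolution of $D\otimes_KI$. Each summand $S(-j)$ of $G$ contributes $\dim_KD$ copies of $P(-j)$. The differential maps such a summand into summands $U(-j')$ with $j'<j$, so the resolution is minimal over $P$.
\end{proof}

We use the standard fact that passing from a graded submodule of a free module to an initial submodule, for a weight or a monomial order, preserves the Hilbert function and does not decrease graded Betti numbers; see \cite[Chapter 15]{Eisenbud} and \cite[Section 8.3]{MS}.

\begin{theorem}\label{main}
Let $k$ be a field and $\delta\ge2$ an integer which is either $2$ or a power of the characteristic of $k$. If a homogeneous ideal $I\subseteq S$ contains a regular sequence $f_1,\dots,f_c$ of forms of degree $\delta$, then there is a lex-plus-powers ideal $J\supseteq(x_1^\delta,\dots,x_c^\delta)$ with the Hilbert function of $I$, and $\beta_{i,j}(I)\le\beta_{i,j}(J)$ for all $i,j$.
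\end{theorem}

\begin{proof}
By \cite{CL} and \cite{MM}, the theorem holds over every field for ideals containing $x_1^\delta,\dots,x_c^\delta$. So it suffices to find a monomial ideal $J$ containing these powers, with the Hilbert function of $I$ and with Betti numbers at least those of $I$. These invariants are unchanged by field extension. We may therefore assume that $k$ is algebraically closed, and we may construct $J$ over any extension of $k$.

After a linear change of coordinates, $f_1,\dots,f_c,x_{c+1},\dots,x_n$ is a regular sequence. Give $x_1,\dots,x_c$ weight one and the other variables weight zero. The initial ideal of $I$ for this weight contains the regular sequence $f_j(x_1,\dots,x_c,0,\dots,0)$, $1\le j\le c$. Replacing $I$ by it, we may assume that $f_1,\dots,f_c\in k[x_1,\dots,x_c]$.

Take $Q$, $Z$ and $T$ from Proposition \ref{construction}. The algebra $Q^{\otimes c}$ is regular, with central polynomial subring $Z^{\otimes c}$. Let $K$ be the fraction field of $Z^{\otimes c}$. By Corollary \ref{division},
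\[D=Q^{\otimes c}\otimes_{Z^{\otimes c}}K\]
is a division algebra. From now on we extend $S$ and $I$ to $K$.

For $i\le c$, let $t_i\in D\otimes_KS_1$ be the copy of $T$ with coefficients in the $i$th tensor factor. For $i>c$ set $t_i=x_i$. These elements commute, and
\[t_i^\delta=\sum_{j=1}^cz_{ij}f_j\qquad(1\le i\le c),\]
where the $z_{ij}\in K$ are algebraically independent over $k$. The matrix $(z_{ij})$ is thus invertible, so the left ideal generated by the $t_i$ contains $f_1,\dots,f_c,x_{c+1},\dots,x_n$. Hence Lemma \ref{coordinates} applies. Let $N\subseteq D\otimes_KP$ be the submodule it associates to $I$. It contains $1\otimes y_i^\delta$ for $i\le c$.

Fix a monomial order on $P$. For a monomial $u$, let $V_u\subseteq D$ be the set of coefficients of $u$ in those elements of $N$ which involve no monomial larger than $u$. Since $N$ is stable under left multiplication by $D$, the set $V_u$ is a left ideal, so it is $0$ or $D$. Since $N$ is a $P$-module, $V_u\subseteq V_{uy_i}$. The monomials $u$ with $V_u=D$ therefore span a monomial ideal $J\subseteq P$, and $J$ contains $y_1^\delta,\dots,y_c^\delta$.

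Choose an ordered $K$-basis of $D$, and order the monomials $b\otimes u$ of the free module $D\otimes_KP$ first by $u$ and then by $b$. Then $\ini(N)=D\otimes_KJ$. By Lemma \ref{coordinates}, $J$ has the Hilbert function of $I$, and
\[(\dim_KD)\,\beta_{i,j}(I)=\beta_{i,j}^P(N)\le\beta^P_{i,j}(\ini(N))=(\dim_KD)\,\beta_{i,j}(J).\qedhere\]
\end{proof}

The next statement is the Cayley--Bacharach conjecture of \cite{EGH93,EGH96} in the degrees covered above.

\begin{corollary}\label{CB}
Let $k$ and $\delta$ be as in Theorem \ref{main}, and let $\Gamma\subseteq\mathbb P^c_k$ be a zero-dimensional complete intersection of $c$ hypersurfaces of degree $\delta$. Let $X$ be a hypersurface of degree $m=a(\delta-1)+b$, where $0\le a<c$ and $0\le b<\delta-1$. If $X$ does not contain $\Gamma$, then
\[\deg(\Gamma\cap X)\le\delta^c-(\delta-b)\,\delta^{c-a-1}.\]
For quadrics this reads $\deg(\Gamma\cap X)\le2^c-2^{c-m}$.
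\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the ideal generated by the equations of $\Gamma$ and $X$. Comparing Hilbert functions, we see that $J$ contains a monomial $u$ of degree $m$ outside $(x_1^\delta,\dots,x_c^\delta)$. Let $u_1,\dots,u_c<\delta$ be its exponents in $x_1,\dots,x_c$. In each large degree there are $\delta^c$ monomials outside $(x_1^\delta,\dots,x_c^\delta)$, and $\prod_i(\delta-u_i)$ of them are multiples of $u$. This product does not increase when an exponent is raised, or when a unit is moved from one exponent to another that is at least as large. Since $\sum_iu_i\le m$, it is at least $(\delta-b)\delta^{c-a-1}$.
\end{proof}

\begin{corollary}
Over any field, the $h$-vector of a standard graded Cohen--Macaulay algebra defined by quadrics is the $f$-vector of a simplicial complex.
\end{corollary}

\begin{proof}
We may assume that the field is infinite and pass to an artinian reduction $S/I$. The ideal $I$ is generated by quadrics and has height $n$, so it contains a regular sequence of $n$ quadrics. The monomials outside the ideal $J$ of Theorem \ref{main} are squarefree and form the required complex.
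\end{proof}

\begin{chunk}
A standard graded artinian algebra $A$ has the \textit{Sperner property} if every ideal of $A$ can be generated by $\max_j\dim_kA_j$ elements. Every $A'=k[y_1,\dots,y_n]/(y_1^{a_1},\dots,y_n^{a_n})$ has this property. Indeed, an ideal of $A'$ needs no more generators than its initial ideal. The minimal generators of the latter form an antichain in a product of chains, and such an antichain is no larger than the largest level \cite{dBTK}.

For the general case, matrix coefficients suffice. By \cite[Section 1]{HUB}, a nonzero form $f$ of degree $a$ admits a factorization $f\cdot\mathrm{Id}=B_1\cdots B_a$ into square matrices of linear forms. Every cyclic permutation of this product also equals $f\cdot\mathrm{Id}$. Placing the $B_i$ in a cyclic block matrix gives a square matrix $T$ of linear forms with $T^a=f\cdot\mathrm{Id}$.
\end{chunk}

\begin{theorem}\label{sperner}
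Over any field, every standard graded artinian complete intersection has the Sperner property.
\end{theorem}

\begin{proof}
Write $A=S/(f_1,\dots,f_n)$ with $\deg f_i=a_i$, and let $\m$ be its maximal ideal. Choose matrices $T_i$ of linear forms with $T_i^{a_i}=f_i\cdot\mathrm{Id}$. Let $D$ be the tensor product of the corresponding matrix algebras, let $r=\dim_kD$, and let $t_i$ be the copy of $T_i$ in the $i$th factor. The $t_i$ commute and $t_i^{a_i}=f_i$. Lemma \ref{coordinates} therefore identifies $D\otimes_kA$ with the free $A'$-module $D\otimes_kA'$ of rank $r$.

Let $I\subseteq A$ be any ideal, and write $\mu$ for the minimal number of generators. The $A'$-submodule $N=D\otimes_kI$ satisfies $(y_1,\dots,y_n)N\subseteq D\otimes_k\m I$, so $r\mu_A(I)\le\mu_{A'}(N)$. As a submodule of a free module of rank $r$, the module $N$ has a filtration whose $r$ quotients are ideals of $A'$. Hence $\mu_{A'}(N)\le r\max_j\dim_kA'_j$. Since $A$ and $A'$ have the same Hilbert function, the result follows.
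\end{proof}

\section{Examples.}

In this section we show that the proof of Theorem \ref{main} needs noncommutative coefficients, and that matrices do not suffice for it. We end with the obstacles that arise for other degrees.

\begin{example}
Let $k$ be algebraically closed and $n=c\ge3$. The squares of linear forms make up a cone of dimension $c$ in the space of quadrics, which has dimension $\binom{c+1}{2}\ge2c$. So the ideal generated by $c$ general quadrics contains no nonzero square of a linear form. For any coordinates and any monomial order, a quadric whose initial monomial is the square of the smallest variable is a multiple of that square. Consequently no initial ideal of this complete intersection, in ordinary coordinates, contains the squares of all the variables.
\end{example}

\begin{example}
Let $S=k[x_1,x_2]$ and $I=(x_1,x_2^2)$. Take $D=M_2(k)$, with matrix units $E_{ij}$, and put
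\[t_1=\begin{pmatrix}x_1&0\\0&x_2\end{pmatrix},\qquad t_2=\begin{pmatrix}x_2&0\\0&x_1\end{pmatrix}.\]
Lemma \ref{coordinates} applies, and $t_1^2,t_2^2\in D\otimes_k(x_1^2,x_2^2)$. We have $x_1=E_{11}t_1+E_{22}t_2$. For an order with $y_1>y_2$, the left ideals in the proof of Theorem \ref{main} are $V_{y_1}=DE_{11}$ and $V_{y_2}=DE_{22}$. Thus $\ini(N)$ is not of the form $D\otimes_kJ$. With matrix coefficients, the argument only expresses the Hilbert function of $I$ as an average of Hilbert functions of monomial ideals. Corollary \ref{division} is what makes these ideals coincide.
\end{example}

\begin{example}\label{limits}
Let $D$ be a finite-dimensional division algebra over a field $K\supseteq k$, and let $T$ be a linear form with coefficients in $D$.

Suppose first that $T^a$ is a $D$-linear combination of forms having a common zero $v\in k^n$. Then $T(v)^a=0$, so $T(v)=0$. In a regular sequence of unequal degrees, the forms of smallest degree may have common zeros spanning $k^n$, and then $T=0$. So Proposition \ref{construction} has no direct analogue for unequal degrees.

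Suppose next that $T^a=\sum_jz_jf_j$, where $f_1,\dots,f_c$ is a regular sequence of forms of degree $a$ with $c\ge2$, and $K$ is a rational function field over $k$ with the $z_j$ among its variables. The right side is irreducible over $K$ by Gauss's lemma. Taking the determinant of left multiplication on $D\otimes_KK[x_1,\dots,x_n]$ shows that $a$ divides $\dim_KD$. The algebras constructed here have dimension a power of $2$ or of $\operatorname{char}k$, so a common degree such as $a=3$ in characteristic $5$ would require different ones.
\end{example}

\end{document}
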